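# Sparsifying Weighted Graphs to Nearly Optimal Size in Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $(1\pm\epsilon)$-cut sparsifier of a graph is a subgraph with new edge weights in which no cut changes by more than an $\epsilon$ fraction. Forster and de Vos compute one with $O(n\log n/\epsilon^2)$ edges in time $O(m\cdot\min(\alpha(n)\log(m/n),\log n))$. We improve both bounds. Our algorithm runs in $O(m)$ time and returns $O(n(\log\log n)^{30}/\epsilon^2)$ edges, for every $\epsilon\in(0,1)$ and for unbounded integer weights. With high probability the output is even a spectral sparsifier. The running time is optimal, and the size is optimal up to a power of $\log\log n$. At this size, independent sampling can fail on small sets of vertices. Our main tool is a test, based on complex interpolation, that locates all such failures in one pass over the edges.

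## 1 Introduction

The cost of solving a cut problem usually grows with the number of edges. Benczúr and Karger [BK15] showed that one can first pass to a sparse reweighted subgraph in which every cut keeps its weight up to a factor $1\pm\epsilon$. Such a subgraph is a *cut sparsifier*. It is a *spectral sparsifier* [ST11] if it preserves the whole Laplacian quadratic form in the same sense. The best one can hope for is $O(n/\epsilon^2)$ edges [BSS12, ACK+16] and $O(m)$ time.

Earlier algorithms can be grouped by the size of their output. For size $O(n\log^2n/\epsilon^2)$, Fung, Hariharan, Harvey, and Panigrahi [FHHP19] achieve linear time when the weights are polynomially bounded. Koutis, Levin, and Peng [KLP16] obtain spectral sparsifiers in linear time for sufficiently dense unweighted graphs.

For size $O(n\log n/\epsilon^2)$, Fung et al. achieve linear time on unweighted graphs. Forster and de Vos [FV21] extend this algorithm to arbitrary integer weights by packing maximum spanning forests. Their running time is $O(m\cdot\min(\alpha(n)\log(m/n),\log n))$, and they raise the question of reaching $O(m)$.

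The optimal size $O(n/\epsilon^2)$ is due to Batson, Spielman, and Srivastava [BSS12]. Nearly linear time constructions were given by Lee and Sun [LS17], by Jambulapati, Reis, and Tian [JRT24], and recently by Vaughn [Vau26]. Their running times lose powers of both $\log n$ and $1/\epsilon$.

We obtain linear time with an overhead in size that is only polynomial in $\log\log n$.

**Theorem 1.1.** *There is an algorithm that, given a graph $G$ with positive integer weights and any $\epsilon\in(0,1)$, runs in time $O(m)$ and returns a reweighted subgraph $G_\epsilon$ with $O(n(\log\log n)^{30}/\epsilon^2)$ edges. With high probability, $G_\epsilon$ is a $(1\pm\epsilon)$-spectral sparsifier, and hence a $(1\pm\epsilon)$-cut sparsifier, for $G$.*

The time bound holds in the worst case on the word RAM (Section 2.2). We know of no earlier linear-time algorithm in the literature with $o(n\log n/\epsilon^2)$ edges, even for unweighted graphs and constant $\epsilon$. We do not reach the optimal size. The exponent $30$ is not optimized, and the gain is asymptotic rather than practical.

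| Algorithm | Weights | Size | Running time |
|---|---|---|---|
| [FHHP19] | polynomial | $O(n\log^2n/\epsilon^2)$ | $O(m)$ |
| [FHHP19] | none | $O(n\log n/\epsilon^2)$ | $O(m)$ |
| [BK15] | unbounded | $O(n\log n/\epsilon^2)$ | $O(m\log^3n)$ |
| [FV21] | unbounded | $O(n\log n/\epsilon^2)$ | $O(m\min(\alpha(n)\log\frac mn,\log n))$ |
| [Vau26] | unbounded | $O(n/\epsilon^2)$ | $O(\epsilon^{-3}(m\log^2n+n\log^3n(\log\log n)^4))$ |
| This paper | unbounded | $O(n(\log\log n)^{30}/\epsilon^2)$ | $O(m)$ |

*Figure 1: Algorithms for computing cut sparsifiers.*

Section 2 collects notation and known results. Sections 3 and 4 develop two independent subroutines, which Section 5 combines into the algorithm. The tail bounds we use are in Appendix A.

### Technical Overview

We remove a constant fraction of the edges at a time, as in [FHHP19, FV21] and in discrepancy-based sparsification [RR20, JRT24]. The basic step gives each edge a random sign, deletes the negative edges, and doubles the positive ones. On a disjoint union of small cliques this step almost surely damages some clique. We therefore have to find the places where the signs are bad.

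Consider first the signed adjacency matrix $A$ of a graph of polylogarithmic degree. Bilu and Linial [BL06] showed that only small connected sets can make $\|A\|$ large. Power iteration could find them, but it needs many passes over the edges. We instead write $A=A_1+\dots+A_D$ as a sum of matchings and apply, just once, a product of factors close to $\exp(z\theta A_t)$, for a small $\theta$.

For a given $z$, this product may fail to amplify a bad vector. However, it is a contraction for imaginary $z$, and its derivative at $0$ is $\theta A$. This forces growth elsewhere in the complex plane. The same principle underlies the multivariate Golden–Thompson inequalities of Sutter, Berta, and Tomamichel [SBT17] and of Garg, Lee, Song, and Srivastava [GLSS18]. We turn it into an algorithm by running $\Theta(\log n/\log\log n)$ values of $z$ side by side in $O(1)$ words. Injected noise keeps rounding errors from hiding the growth.

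To pass from adjacency matrices to relative error in a weighted graph, we group the ends of the edges into *ports*. The difference across an edge becomes the sum of one term for each of its two ports and a very small remainder. The port terms are governed by the signed adjacency matrix and the signed degrees of the port graph. The remainders are small enough for matrix concentration. We remove the weights with a maximum spanning forest, in the spirit of the windowing of [BK15]. We make the remainders small by local partitioning [ACL06, ST13], which we run on a sample of the edges to save time.

## 2 Notation and Review

The input $G=(V,E)$ is a simple graph with $n$ vertices, none isolated, and $m$ edges of weights $w_e\in\{1,\dots,W\}$. Parallel edges can be merged beforehand. We write
$$L_G(x)=\sum_{e=\{a,b\}\in E}w_e(x_a-x_b)^2 .$$
A reweighted subgraph $H$ is a $(1\pm\epsilon)$-spectral sparsifier if $|L_H(x)-L_G(x)|\le\epsilon L_G(x)$ for all $x\in\mathbb R^V$. Indicator vectors give the statement for cuts.

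Throughout, $\log$ is to base two and
$$\ell=\lceil\log\log n\rceil .$$
We assume that $n$ exceeds a large constant, since otherwise we can return $G$. *Polylogarithmic* means $\log^{O(1)}n$. *With high probability* (w.h.p.) means with probability at least $1-n^{-c}$ for any prescribed constant $c$. Hidden constants may depend on $c$. We use $\|\cdot\|$ for Euclidean and operator norms, $\mathbf 1_u$ and $\mathbf 1_S$ for indicator vectors, and $\ln^+t=\max(0,\ln t)$.

### 2.1 Known Results

**Theorem 2.1** ([ST11]). *There is a constant $c_0\ge1$ with the following property. Given a weighted graph $G'$ with $n$ vertices and $m'$ edges, one can w.h.p. compute in time $O((m'+n)\log^{c_0}n)$ a reweighted subgraph $H$ with $O(n\log^{c_0}n)$ edges and $L_{G'}/8\le L_H\le L_{G'}$, whose weights are powers of four.*

This form follows by scaling a $(1\pm\frac13)$-sparsifier by $3/4$ and rounding its weights down.

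**Theorem 2.2** ([SW19]). *Given an unweighted multigraph with $m'$ edges and a parameter $\phi$, one can partition the vertices in time $O(m'\log^4m'/\phi)$ so that, with high probability in $m'$, only $O(\phi m'\log^3m')$ edges join different parts and every part has conductance at least $\phi$. Volumes are measured by the degrees in the whole graph, loops included.*

**Theorem 2.3** ([BL06, Lemma 3.3]). *Let $A$ be symmetric with zero diagonal and rows of $\ell_1$-norm at most $d$. Let $\alpha\le d$. If $|\mathbf 1_S^TA\mathbf 1_T|\le\alpha\sqrt{|S||T|}$ for all disjoint $S,T$, then $\|A\|=O(\alpha(1+\log(d/\alpha)))$.*

We also use that a maximum spanning forest can be found in linear time w.h.p. [KKT95], and that lowest common ancestors take constant time after linear preprocessing [HT84].

The next lemma transfers properties from a sample to all edges. It is a Chernoff bound followed by a union bound.

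**Lemma 2.4.** *Let $\mathcal B$ be a fixed family of edge sets, and sample each edge independently with probability $q$. If $qs\ge\max(16\ln|\mathcal B|,\sqrt n)$, then w.h.p. every set in $\mathcal B$ with at least $s$ edges contains at least $qs/2$ sampled edges.*

### 2.2 The Computational Model

As in [FV21], words have $\Theta(\log W+\log n)$ bits. Arithmetic, integer logarithms, bitwise operations, memory accesses, and drawing a random word take constant time. Individual random choices are made with $O(\log n)$ bits of accuracy, which changes all probabilities negligibly.

We use *packing*. Suppose a function on $O(\ell)$-bit arguments, with $O(\ell)$-bit values, is computable in polylogarithmic time. Then it can be applied to $O(\log n/\ell)$ consecutive fields in constant time. To do so, cut the fields into $O(1)$ blocks of at most $\frac12\log n$ bits and look up each block in a table. The table is built in $o(n)$ time.

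## 3 Testing a Random Signing in Linear Time

Let $P$ be a loopless multigraph on $N$ vertices, where $n\le N\le n^2$. Suppose its degrees are at most $\Delta$, a power of two with $2\le\Delta\le\log^3n$. Each edge has a number $\omega_e\in[1,2]$ and an independent uniform sign $s_e$. Let $A$ be the symmetric matrix with $A_{uv}=\sum_{e=uv}s_e\omega_e$.

**Theorem 3.1.** *There is an algorithm that w.h.p. runs in time $O(N\Delta)$ and flags $O(N/\log^4n)$ vertices, such that the principal submatrix of $A$ on the unflagged vertices has norm $O(\sqrt\Delta\,\ell^2)$. The probability is over the signs and the choices of the algorithm.*

### 3.1 The Test

Round each $\omega_e$ to a multiple of $1/\Delta$. This changes the norm of each principal submatrix by at most $1$.

Split the edges into $D=4\Delta$ matchings by trying random colors for each edge until one is free at both ends. Each try succeeds with probability at least $1/2$, so this takes time $O(N\Delta)$ w.h.p. Let $A=A_1+\dots+A_D$ be the corresponding decomposition, so that $\|A_t\|\le2$. Let $\theta$ be the largest power of two that is at most $1/(20\sqrt D)$, and put
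$$\Gamma_t(z)=I+z\theta A_t+z^2\theta^2A_t^2 .$$
This matrix equals its transpose and has norm at most $3/2$ for $|z|\le8$. If $z$ is imaginary and $|z|\le1$, it is a contraction, because $|1+ir-r^2|^2=1-r^2+r^4\le1$ for real $|r|\le1$.

Let $Q$ be a power of two with $Q=\Theta(\log n/\ell)$. Let $z_1,\dots,z_Q$ be equally spaced on the boundary of the square with corners $\pm1\pm i$, starting at a corner. Put $B=2^{12\ell}$ and $M=B^2$. For each $j\le Q$, start with $y^j_0=0\in\mathbb C^N$ and compute
$$y^j_t=\operatorname{round}\big(\Gamma_t(z_j)\,y^j_{t-1}+U^j_t\big),\qquad t=1,\dots,D.$$
Here all real and imaginary parts of all $U^j_t$ are independent and uniform on $[-M/2,M/2]$. Each real and imaginary part is rounded to the nearest integer. We **flag** $u$ if $|y^j_D(u)|>M\log^4n$ for some $j$.

Omitting $j$, write $y_t=\Gamma_ty_{t-1}+\nu_t$ with $\nu_t=U_t+\varphi_t$. Since $M$ is an integer, the real coordinates of the rounding error $\varphi_t$ are independent and uniform on $[-\frac12,\frac12]$, conditionally on the signs and on the earlier rounds. They are not independent of $U_t$. Under the same conditioning, the real coordinates of $\nu_t$ are independent, centered, and bounded by $M$.

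### 3.2 Time Complexity and Number of Flags

**Lemma 3.2.** *There is $H=\Theta(\sqrt{\log n})$ such that w.h.p. $\|\Gamma_{r+1}(z)\cdots\Gamma_t(z)\mathbf 1_u\|\le e^H$ for all $u$, all $r\le t$, and all $|z|\le4$.*

*Proof.* For fixed $|z|=8$ and $v\ne0$,
$$\ln\frac{\|\Gamma_t(z)v\|}{\|v\|}\le\theta\operatorname{Re}(z)\frac{v^*A_tv}{\|v\|^2}+O(\theta^2).$$
The first term is centered and is $O(\theta)$. Hoeffding's lemma gives $\mathbb E\|\Gamma_tv\|^p\le e^{O(p^2\theta^2)}\|v\|^p$ for $p\ge1$. The matchings have independent signs and $D\theta^2\le1$. Hence the $p$-th power of the norm in the statement has expectation $e^{O(p^2)}$ on $|z|=8$.

This $p$-th power is subharmonic in $z$, so its maximum on $|z|\le4$ is at most three times its mean on $|z|=8$. Markov's inequality with $p=\sqrt{\log n}$ and a union bound finish the proof. ∎

**Lemma 3.3.** *W.h.p. the test flags $O(N/\log^4n)$ vertices and takes time $O(N\Delta)$.*

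*Proof.* We have $y_t(u)=\sum_{r\le t}(\Gamma_{r+1}\cdots\Gamma_t\mathbf 1_u)^T\nu_r$. By Lemma 3.2 and Azuma's inequality, w.h.p. all these entries have modulus at most $n^{0.01}$.

Let $\Phi_t=\sum_j\|y_t^j\|^2$. Condition on the signs and noise of the rounds before $t$, and assume that the entries so far obey this bound. Then $\Phi_t$ is a sum of at most $N$ independent terms, one for each edge of the $t$-th matching and each unmatched vertex. Each term is at most $n^{0.1}$. The mean of the sum is at most $(1+O(\theta^2))\Phi_{t-1}+2NQM^2$, and by Hoeffding's inequality the sum w.h.p. exceeds its mean by at most $N$. Consequently
$$\Phi_t=O(DNQM^2)=O(NM^2\log^4n)\quad\text{for all }t.$$
This bounds the number of flags.

The entries of $\Gamma_t(z_j)$ are dyadic numbers with $O(\ell)$ bits, so only $O(\ell)$ bits of each noise coordinate affect the result. Each vertex stores $2Q$ integers. Write them in two's complement with digits of $\Theta(\ell)$ bits, using as many digits as the largest of them needs. Pack the digits of equal significance into $O(1)$ words.

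The update at an edge or an unmatched vertex proceeds digit by digit, with an $O(\ell)$-bit carry for each integer. By packing, each digit position takes constant time for all $j$ together. Round $t+1$ therefore takes time
$$O\Big(\sum_u\Big(1+\tfrac1\ell\log\big(2+\max_j|y_t^j(u)|^2\big)\Big)\Big)=O\Big(N+\tfrac N\ell\log(2+\Phi_t/N)\Big)=O(N),$$
by concavity of the logarithm. ∎

### 3.3 Correctness

We first show that a large derivative at $0$ is visible at the points $z_j$.

**Lemma 3.4.** *Let $f$ be a polynomial with $f(0)=1$ and $|f|\le1$ on the segment $[-i,i]$. Suppose $|f|\le e^H$ on $|z|\le4$, where $H\ge1$. Then*
$$|\operatorname{Re}f'(0)|=O\Big(1+\frac{H^2}Q+\frac1Q\sum_{j}\ln^+|f(z_j)|\Big).$$

*Proof.* The function $\psi=\ln^+|f|$ is subharmonic and vanishes on $[-i,i]$. Let $\mu$ be its maximum on $|z|=\frac12$. In the right half of that disk, the arc has harmonic measure $\frac4\pi\arctan(2x)$ from a real point $x$. So $\psi(x)\le8\mu x/\pi$. The same holds in the left half, and letting $x\to0$ gives $|\operatorname{Re}f'(0)|\le8\mu/\pi$.

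From any point with $|z|\le\frac12$, harmonic measure on the boundary of the square has density at most $2/\pi$, by comparison with a half-plane. Thus $\mu\le\frac2\pi\int\psi$, where the integral is over that boundary.

By Cauchy's estimates, a Taylor polynomial $g$ of degree $O(H)$ satisfies $|f-g|\le1$ on $|z|\le2$. There $\ln^+|g|$ differs from $\psi$ by at most $1$. On each side of the square, $|g|^2$ is a real polynomial of degree $O(H)$. The part of the boundary where $|g|>e^t$ therefore consists of $O(H)$ intervals. Its length differs by $O(H/Q)$ from $8/Q$ times the number of points $z_j$ in it. Integrating over $0\le t\le H+1$ proves the lemma. ∎

Next we show that such growth causes a flag.

**Lemma 3.5.** *For every constant $c$ there is a constant $C$ with the following property. Fix the signs and a real unit vector $x$ with at most $\log n$ nonzero entries. Let $f(z)=x^T\Gamma_D(z)\cdots\Gamma_1(z)x$. If $\sum_j\ln^+|f(z_j)|\ge CQ\ell$, then with probability at least $1-n^{-c}$ some vertex in the support of $x$ is flagged.*

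*Proof.* For a fixed $j$, define
$$\beta_t=\Gamma_{t+1}\cdots\Gamma_Dx,\qquad X_t=\beta_t^Ty_t,\qquad\sigma_t^2=\sum_{r>t}\|\beta_r\|^2 .$$
Then $X_t-X_{t-1}=\beta_t^T\nu_t$ and $X_D=x^Ty_D$. We also have $\sigma_{D-1}=1$, $\sigma_{t-1}\le2\sigma_t$ for $t<D$, and $|f(z_j)|\le\|\beta_0\|\le2\sigma_0$.

By Azuma's inequality, $|X_D-X_t|\le M\sigma_t\log n$ for all $t$ and $j$, except with probability $n^{-c}/2$. If in addition the support of $x$ is unflagged, then
$$|X_t|\le M\sigma_t\log^5n\qquad\text{for all }t<D\text{ and all }j.\tag{1}$$
We show that (1) is unlikely.

Put $t_0=D-1$. Let $t_i$ be the largest $t\ge0$ with $\sigma_t\ge B\sigma_{t_{i-1}}$, for as long as one exists. This gives times $t_0>\dots>t_{k_j}$ with $\sigma_{t_i}\le2B\sigma_{t_{i-1}}$, and so $|f(z_j)|\le(2B)^{k_j+1}$.

Condition on the rounds up to $t_i$. Then
$$\operatorname{Re}(X_{t_{i-1}}-X_{t_i})=\langle v,U\rangle+\langle v,\varphi\rangle .$$
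Here $U$ and $\varphi$ list the real coordinates of the noise and rounding errors of the rounds in $(t_i,t_{i-1}]$. The vector $v$ is fixed, and $\|v\|^2=\sigma_{t_i}^2-\sigma_{t_{i-1}}^2\ge(B\sigma_{t_{i-1}}/2)^2$.

By Chebyshev's inequality, $|\langle v,\varphi\rangle|\le B\|v\|$ except with probability $B^{-2}$. In that case, (1) at time $t_{i-1}$ confines $\langle v,U\rangle$ to a fixed interval of length $2M\sigma_{t_{i-1}}\log^5n+2B\|v\|$. By Theorem A.4, the density of $\langle v,U\rangle$ is at most $\sqrt2/(M\|v\|)$. So (1) holds at time $t_{i-1}$ with conditional probability $O(\log^5n/B)\le B^{-1/2}$.

The runs for different $j$ are independent. Hence (1) has probability at most $B^{-\sum_jk_j/2}$. The hypothesis gives $\sum_jk_j\ge(C/13-1)Q$, and $B^Q=n^{\Theta(1)}$. The claim follows for large $C$. ∎

*Proof of Theorem 3.1.* Let $\alpha=C'\sqrt\Delta\,\ell$ for a large constant $C'$. Call a pair of disjoint sets $S,T$ *bad* if $S\cup T$ is connected in $P$ and $|\mathbf 1_S^TA\mathbf 1_T|>\alpha\sqrt{|S||T|}$. There are at most $N(2e\Delta)^k=N2^{O(\ell k)}$ pairs whose union is connected and has size $k$.

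Large pairs are handled as in [BL06]. At most $\Delta\min(|S|,|T|)$ edges join $S$ and $T$, so a pair is bad with probability at most $2\exp(-C'^2\ell^2k/16)$. W.h.p. no pair with $k\ge\log n/\ell$ is bad.

There are $n^{O(1)}$ smaller pairs. Fix signs satisfying Lemma 3.2, and consider a small bad pair. One of the two vectors
$$x=\frac1{\sqrt2}\Big(\frac{\mathbf 1_S}{\sqrt{|S|}}\pm\frac{\mathbf 1_T}{\sqrt{|T|}}\Big)$$
has $|x^TAx|>\alpha$. Its function $f$ satisfies the hypotheses of Lemma 3.4 with $2H$ in place of $H$. Moreover, $f'(0)=\theta x^TAx$ is real and has absolute value $\Omega(C'\ell)$. Since $H^2/Q=O(\ell)$, the hypothesis of Lemma 3.5 holds when $C'$ is large. A union bound shows that w.h.p. every bad pair contains a flagged vertex.

Splitting into connected components and applying Cauchy–Schwarz, we get $|\mathbf 1_S^TA\mathbf 1_T|\le\alpha\sqrt{|S||T|}$ for all disjoint sets of unflagged vertices. The rows of $A$ have $\ell_1$-norm at most $2\Delta$. Theorem 2.3 gives the norm bound $O(\alpha\ell)$, which is trivial if $\alpha>2\Delta$. Lemma 3.3 gives the remaining claims. ∎

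## 4 A Port System

In this section, $d=m/n\ge\ell^{20}$, and $\Delta$ is the power of two in $(d/(2\ell^2),d/\ell^2]$. There is no upper bound on $\Delta$ other than $\Delta\le n$. Put $Z=\log^{13}n$ and $Z_1=\lceil\log^{14}n\rceil$. The *class* $\bar w_e$ of an edge is the largest power of two that is at most $w_e$.

**Definition 4.1.** A *port system* of quality $\kappa\ge1$ is a bipartite multigraph $P$ with degrees at most $\Delta$, whose vertices are called *ports* and whose edge set $F$ is a subset of $E$. Parallel edges of $P$ must have the same class. Moreover, there must exist linear forms $y_u$ and $r_e$ on $\mathbb R^V$ with the following property. For every $x$ and every edge $e\in F$, suitably oriented as $(a,b)$ and with ports $u,v$,
$$\sqrt{\bar w_e}\,(x_a-x_b)=y_u(x)+y_v(x)+r_e(x),$$
$$\sum_uy_u(x)^2\le\frac\kappa\Delta L_G(x),\qquad r_e(x)^2\le\frac{L_G(x)}{\Delta Z}.$$

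The forms are used only in the analysis and are never computed.

**Theorem 4.2.** *W.h.p. one can compute in time $O(m)$ a port system of quality $\kappa=O(\ell^{11})$ with $|F|\ge m/8$ and $N$ ports, where $n\le N\le3m/\Delta$.*

### 4.1 Removing the Weights

Let $Z_0=\log^{2c_0+3}n$. Given a forest $T$ with weights $t_f$, let $\beta(e)$ be the least weight on the path in $T$ between the endpoints of $e$, or $0$ if there is no such path. Call $e$ *good* if $\beta(e)\ge w_ed/Z_0$.

**Lemma 4.3.** *W.h.p. one can compute in time $O(m)$ a forest $T$, whose weights are powers of four, such that $L_T\le L_G$ and at least $3m/4$ edges are good.*

*Proof.* If $d\le\log^{c_0+2}n$, take a maximum spanning forest and round its weights down. Then all edges are good.

Otherwise, form $G'$ by sampling edges with probability $q=\log^{-c_0}n$, without changing their weights. Apply Theorem 2.1 to $G'$, and let $T$ be a maximum spanning forest of the result $H$. Then $L_T\le L_H\le L_G$.

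For $t>0$, sum the cut inequalities over the components formed by the edges of $T$ of weight at least $t$. This gives
$$\sum_{e\in G':\,\beta(e)<t}w_e\le8\sum_{f\in H:\,\beta(f)<t}t_f .$$
Integrate against $dt/t^2$. Since $\beta(f)\ge t_f$ for $f\in H$, we obtain $\sum_{e\in G'}w_e/\beta(e)\le8|E(H)|$. So only $O(m\log^{c_0}n/Z_0)=o(qm)$ sampled edges fail to be good.

The set of edges of $G$ that are not good is determined by the edges of $T$ and the positions of their weights among the numbers $w_ed/Z_0$. There are $2^{O(n\log n)}$ such sets, while $qm\ge n\log^2n$. Apply Lemma 2.4 with $s=m/4$. ∎

**Lemma 4.4.** *W.h.p. one can find one of the following in time $O(m)$.*

*(a) At least $m/4$ edges $e=\{a,b\}$ with $\bar w_e(x_a-x_b)^2\le L_G(x)/(\Delta Z_1)$ for all $x$.*

*(b) A loopless multigraph $P_0$ with degrees at most $\Delta$ on $N\in[m/\Delta,3m/\Delta]$ ports, whose edges are at least $m/2$ edges of $G$. Edges at a common port have the same class. There are a linear map $x\mapsto\hat x\in\mathbb R^N$ and numbers $\zeta_u=\zeta_u(x)$ with*
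$$\sum_u\zeta_u^2=O\Big(\frac{L_G(x)}{\Delta Z_1}\Big),$$
*such that $|\sqrt{\bar w_e}\,x_a-\hat x_u|\le\zeta_u$ whenever the end of $e$ at $a$ is attached to port $u$.*

*Proof.* Give each edge $f$ of $T$ the length $l_f=t_f^{-1/2}$. Distances in $T$ fit in $O(1)$ words and can be found in constant time from depths and lowest common ancestors. For a class $w$, put $\rho_w=(w\Delta Z_1)^{-1/2}$. Call a good edge of class $w$ *short* if its endpoints are within distance $\rho_w$, and *long* otherwise.

A short edge satisfies the inequality in (a), since Cauchy–Schwarz along its path gives $(x_a-x_b)^2\le(\sum_f l_f^2)L_T(x)\le\rho_w^2L_G(x)$. So we may assume that at least $m/2$ edges are long.

*Construction.* For each class $w$, list the ends of its long edges in a preorder of $T$. All lists can be built in linear time by hashing the classes into a polynomial range, w.h.p. injectively, and radix sorting. Cut each list greedily into maximal runs with at most $\Delta$ ends, such that the walk in $T$ through the ends of a run has length at most $\rho_w$. The runs are the ports. The two ends of a long edge lie in different ports.

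*Number of ports.* At most $2m/\Delta$ ports have $\Delta$ ends. To count the others, fix a class $w$ that occurs. Call $f\in T$ *heavy* if $t_f\ge wd/Z_0$, and give it mass $\min(1,l_f/\rho_w)$. Let $\mu_w$ be the total mass. A component of the heavy edges that contains a listed end contains a path longer than $\rho_w$, so it has mass at least $1$. Thus there are at most $\mu_w$ such components.

Two disjoint subtrees cannot alternate as $A,B,A,B$ in a preorder, because the descendants of one of their roots form an interval that avoids the other subtree. Hence the list changes component at most $2\mu_w$ times.

Consider a port that was closed because of its length, and extend its walk to the next end. The extended walk either includes a change of component, or consists of heavy edges and has mass at least $1$, counted with multiplicity. The paths between consecutive ends use each edge of $T$ at most twice. So, including the last port, class $w$ has at most $5\mu_w$ ports with fewer than $\Delta$ ends.

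For heavy $f$, the ratio $l_f/\rho_w=(w\Delta Z_1/t_f)^{1/2}$ is at most $(Z_0Z_1)^{1/2}$. It shrinks by a factor $\sqrt2$ when $w$ is halved. Each $f$ therefore has total mass $O(\ell)$ over all classes, and $\sum_w\mu_w=O(n\ell)=o(m/\Delta)$. The lower bound on $N$ holds because there are at least $m$ ends.

*The error.* For a port $u$ of class $w$, let $\hat x_u$ be $\sqrt w$ times the value of $x$ at its first end. Let $\nabla_f$ be the difference of $x$ across $f$, and put $\zeta_u=\sqrt w\sum_f|\nabla_f|$, summed along the walk of $u$. By Cauchy–Schwarz,
$$\zeta_u^2\le w\Big(\sum_fl_f\Big)\Big(\sum_fl_ft_f\nabla_f^2\Big)\le\frac1{\Delta Z_1}\sum_f\frac{l_f}{\rho_w}\,t_f\nabla_f^2 .$$
An edge $f$ occurs at most twice per class, and only in classes with $l_f/\rho_w\le1$. These ratios sum to $O(1)$, which proves the bound. ∎

### 4.2 Anchors

We now subtract from the value at each port $u$ an average $p_u\cdot x$, where $p_u$ is a probability vector that we call its *anchor*. Adjacent ports should have almost the same average.

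**Lemma 4.5.** *Let $P_0$ be as in Lemma 4.4(b), with unit weights. W.h.p. one can discard at most $N\Delta/12$ of its edges in time $O(N\Delta)$, so that there exist probability vectors $p_u$ with the following property. For all $x\in\mathbb R^N$ and every remaining edge $uv$,*
$$\sum_u(x_u-p_u\cdot x)^2=O\Big(\frac{\ell^{11}}\Delta\Big)L_{P_0}(x),\qquad(p_u\cdot x-p_v\cdot x)^2\le\frac{L_{P_0}(x)}{\Delta Z_1}.$$

*Proof.* Let $\delta=1/2000$. Note that $N\ge n$ and $\Delta\ge\ell^{17}$.

**Step 1: a coarse partition.** We split the ports into *parts*, with at most $\delta N\Delta$ edges between parts, such that every part $C$ satisfies
$$\min_{\mu}\ \Delta\sum_{u\in C}(x_u-\mu)^2\le Z_2L_{P_0}(x)\tag{2}$$
for a fixed polylogarithmic $Z_2$.

If $\Delta\ge\log^{12}n$, let every port be a *cluster*. Otherwise, make each component with fewer than $\log^{12}n$ ports a part. It satisfies (2) because it is connected. Cut spanning trees of the other components, bottom up, into connected clusters of between $\log^{12}n$ and $O(\log^{24}n)$ ports. In both cases there are at most $N\Delta/\log^{12}n$ clusters.

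Sample edges with probability $q=\log^{-10}n$, contract the clusters, and add $\lceil q\Delta\rceil$ loops at each cluster. Pad with further loops if needed, so that the result has $\Theta(qN\Delta)$ edges. Apply Theorem 2.2 with $\phi=\log^{-4}n$. This takes time $O(N\Delta)$ and cuts $o(qN\Delta)$ sampled edges. The clusters have $e^{o(qN\Delta)}$ partitions, so Lemma 2.4 bounds the number of cut edges of $P_0$.

Assign to each cluster the value of $x$ at one of its ports. Cheeger's inequality bounds $q\Delta$ times the sum of squared deviations of these values in a part by $2/\phi^2$ times their energy in the contracted sample. For singleton clusters this is (2). In the other case, $\Delta$ and the cluster sizes are polylogarithmic. Each difference inside a cluster or between adjacent clusters is then a sum along a path of polylogarithmic length, and each edge lies on polylogarithmically many of these paths. So (2) follows from Cauchy–Schwarz.

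**Step 2: a sample.** Let $\Delta'$ be the power of two in $(\Delta/(2\ell^7),\Delta/\ell^7]$. Then $\Delta'\ge\sqrt\Delta$. Sample the edges inside parts with probability $\Delta'/(2\Delta)$. Delete edges at ports of degree above $\Delta'$ until no such port remains.

At most $\sum_u(\deg u-\Delta')_+$ edges are deleted. This quantity has mean at most $N\sqrt{\Delta'}$ and changes by at most $2$ with each edge. By Azuma's inequality it is $o(N\Delta')$ w.h.p.

Call the resulting graph $P'$, and let $L'$ be its Laplacian matrix. Step 3 deletes more edges, and the following notation always refers to the current $P'$. Let $\tau=\Theta(\ell^4)$, with a large constant and with $\tau+1$ a power of two. Define
$$R=\Big(I+\frac\tau{\Delta'}L'\Big)^{-1}=\frac1{1+\tau}\sum_{j\ge0}\Big(\frac\tau{1+\tau}\Big)^j\Big(I-\frac{L'}{\Delta'}\Big)^j .$$
This matrix is symmetric and stochastic, and its row $R_u$ is supported on the component of $u$. Put $\mathcal E_u=\sum_vR_{uv}(x_u-x_v)^2$. Since $I-R\preceq\tau L'/\Delta'$,
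$$\sum_u\mathcal E_u=2x^T(I-R)x=O(\ell^{11}/\Delta)\,L_{P_0}(x).\tag{3}$$

We approximate $R_u$ by the push procedure of [ACL06] with a tolerance $\eta$. Start from $\tilde p=0$ and maintain $r=\mathbf 1_u-R^{-1}\tilde p$. While some $r_v\ge\eta$, increase $\tilde p_v$ by $\eta/(1+\tau)$. This preserves $r\ge0$ and $\|\tilde p\|_1+\|r\|_1=1$. It therefore ends in time $O(\Delta'\tau/\eta)$, with $R_{uv}-\eta\le\tilde p_v\le R_{uv}$ for all $v$.

**Step 3: local cuts.** Let $K$ be the least power of two above $768Z_1Z_2$. We maintain a partition of the ports into *pieces*, initially a single one. To *split off* a subset of a piece means to make it a new piece and delete its boundary edges from $P'$. Let $k(u)$ be the minimum of $K$ and the size of the piece of $u$. The *excess* of $u$ is
$$\operatorname{ex}(u)=\sum_v\big(R_{uv}-1/k(u)\big)_+\in[0,1].$$
Our aim is to make the average excess small.

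Let $\gamma\le\delta/20$ be a constant power of two. The *levels* are the numbers $(1+\gamma)^j/K\le1$ with $j\ge0$. There are $J=O(\ell)$ of them. The following *attempt* chooses its scale at random, as in [ST13].

- Pick a port $u$ and a level $h$ uniformly at random. Continue with probability $h$, and only if $h\ge(1+\gamma)/k(u)$.
- Run the push procedure from $u$ with $\eta=\gamma h$, and sweep through the sets $S_t=\{v:\tilde p_v>t\}$ for $t\ge h$.
- If one of them has at least $\delta/(8Jh)$ ports and at most $\Delta'/(h\sqrt{\gamma\tau})$ boundary edges, split it off.

A set that is split off has fewer than $1/h\le k(u)/(1+\gamma)$ ports. So each port is split off at most $J$ times, and the split sets have total size $O(N\ell)$. The number of deleted edges is $O(N\Delta'\ell^2/\sqrt\tau)$, which is at most $\delta N\Delta'/8$ by the choice of $\tau$.

We claim that if $\operatorname{ex}(u)>\delta/2$, then some level yields a split. The entries of $R_u$ that are at least $(1+\delta/4)/k(u)$ sum to at least $\delta/4$. Since $(1+\gamma)^4\le1+\delta/4$, each of them lies in $[(1+\gamma)^2h,(1+\gamma)^3h)$ for a level $h\ge(1+\gamma)/k(u)$. One such interval contains at least $\delta/(8Jh)$ entries. These ports belong to $S_t$ for every $t\in[h,(1+\gamma)h)$.

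Let $g=\min((\tilde p-h)_+,\gamma h)$, entrywise. Then
$$g^TL'g\le g^TL'\tilde p=\frac{\Delta'}\tau g^T(\mathbf 1_u-r-\tilde p)\le\frac{\Delta'\gamma h}\tau .$$
At most $\Delta'/h$ edges meet the support of $g$. By Cauchy–Schwarz,
$$\int_h^{(1+\gamma)h}|\partial S_t|\,dt=\sum_{vv'\in P'}|g_v-g_{v'}|\le\Delta'\sqrt{\gamma/\tau}.$$
So one of these sets has a small enough boundary, which proves the claim.

While the average excess exceeds $\delta$, at least a $\delta/2$ fraction of the ports have excess above $\delta/2$. By the claim, an attempt then splits off $\Omega(1/\ell^2)$ ports in expectation, and it never splits off more than $K$. By Azuma's inequality, w.h.p. only $O(N\ell^3)$ attempts are made in this state.

To decide when to stop, we do the following with probability $N^{-1/2}$ before each attempt. We run the push procedure with $\eta=\delta/K$ from $O(\log n)$ random ports. This gives the average excess within $2\delta$ w.h.p. We stop if the estimate is at most $3\delta$. W.h.p. at most $N$ attempts are made while the average excess is at most $\delta$, and at the end it is at most $5\delta$.

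An attempt costs $O(\Delta'\tau)$ in expectation and $\Delta'\log^{O(1)}n$ in the worst case. The latter also bounds the cost of an estimate. The total time is therefore $O(N\Delta'\ell^7)=O(N\Delta)$ w.h.p.

**Step 4: certification.** Call a piece *small* if it has at most $K$ ports, and *large* otherwise. Let $\pi_u=1/k(u)$ in a small piece and $\pi_u=64/K$ in a large one. A *trial* picks one uniformly random port from each small piece, and picks each port of a large piece independently with probability $64/K$. Let $z$ be the indicator vector of the picked ports.

We compute $Rz$ within $1/K^2$ in each entry. Port $u$ *passes* if its computed value is at least $\pi_u/3$. It is *certified* if it passes at least $4/5$ of $\Theta(\log n)$ independent trials. By Hoeffding's inequality, w.h.p. for all $u$,
$$\Pr[(Rz)_u\ge\pi_u/2]\ge\tfrac9{10}\ \Longrightarrow\ u\text{ is certified}\ \Longrightarrow\ \Pr[(Rz)_u\ge\pi_u/4]\ge\tfrac23 .\tag{4}$$

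Every port with excess at most $1/20$ meets the first condition. In a small piece of size $k$, we have $\sum_v(1/k-R_{uv})_+=\operatorname{ex}(u)$, summed over the piece. So at most $k/10$ of these entries are below $1/(2k)$. In a large piece, $\sum_vz_v\min(R_{uv},1/K)$ has mean at least $0.95\pi_u$ and variance at most $\pi_u/K$, and Chebyshev's inequality applies. Hence at most $100\delta N$ ports are uncertified.

To compute $Rz$, iterate
$$y\leftarrow\frac{z+\tau(I-L'/\Delta')y}{1+\tau}$$
for $O(\tau\ell)$ steps. Each entry of $(I-L'/\Delta')y$ is an average of $\Delta'$ entries of $y$, which we form by a binary tree of pairwise averages. Averaging does not amplify errors, and the computation has polylogarithmic depth. So $O(\ell)$ bits per number suffice, and all trials together occupy $O(\ell)$ words per port.

The vectors $z$ are also generated in packed form, from $O(\ell)$ random bits per choice. The choice in a small piece is then uniform up to $1/K$ in total variation, which the margins in (4) absorb. The total time is $O(N\Delta'\tau\ell^2)=O(N\Delta)$.

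**Step 5: the anchors.** Keep an edge of $P_0$ if its ends are certified and lie in the same component of the final $P'$. Fewer than $\delta N\Delta'/4$ sampled edges were deleted. A partition into components is described by a rooted spanning forest, so there are at most $(\Delta+1)^N$ of them. By Lemma 2.4, at most $\delta N\Delta$ edges inside parts join different components. In total we discard at most $102\delta N\Delta\le N\Delta/12$ edges.

For an uncertified port, put $p_u=\mathbf 1_u$.

For a certified port in a small piece of size $k$, let $p_u$ be uniform on the certified ports of the piece. The second inequality of the lemma is then trivial. By (4), any two certified ports $u,u'$ of the piece have at least $k/3$ common indices $v$ with $R_{uv},R_{u'v}\ge1/(4k)$. Hence $(x_u-x_{u'})^2\le24(\mathcal E_u+\mathcal E_{u'})$. The piece thus contributes at most $48\sum_u\mathcal E_u$, summed over the piece, to the first inequality.

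For a certified port in a large piece, (4) gives
$$\frac{\pi_u}6\le\mathbb E\min((Rz)_u,\pi_u)\le\pi_u\sum_v\min(R_{uv},\pi_u).$$
Let $p_u(v)$ be proportional to $\min(R_{uv},\pi_u)$. Then $p_u\le6R_u$, so $(x_u-p_u\cdot x)^2\le6\mathcal E_u$. Together with (3), this proves the first inequality.

We also have $\|p_u\|^2\le384/K$. For a kept edge $uv$ in a large piece, $p_u-p_v$ sums to zero, is supported in one part, and has squared norm at most $768/K$. The second inequality now follows from (2) and the choice of $K$. ∎

*Proof of Theorem 4.2.* In case (a) of Lemma 4.4, arrange the edges as any simple bipartite graph with degrees at most $\Delta$ and $\lceil m/\Delta\rceil$ ports per side. This is possible because $m/\Delta\ge n\ge\Delta$. Take $y_u=0$.

In case (b), Lemma 4.5 leaves at least $m/4$ edges. A greedy bipartition of the ports keeps half of them. Put $y_u(x)=\hat x_u-p_u\cdot\hat x$ on the left side, and the negative of this on the right side. Orient the edges from left to right. The remainder then satisfies
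$$|r_e(x)|\le\zeta_u+\zeta_v+|p_u\cdot\hat x-p_v\cdot\hat x| .$$
Finally, $L_{P_0}(\hat x)\le3L_G(x)+3\Delta\sum_u\zeta_u^2=O(L_G(x))$. Both inequalities of Definition 4.1 follow, since $Z=o(Z_1)$. ∎

## 5 Sparsification for Weighted Graphs

This section proves the following theorem, which describes one round of the algorithm.

**Theorem 5.1.** *Given a graph $G$ with $m\ge n\ell^{20}$, one can w.h.p. compute in time $O(m)$ a reweighted subgraph $G'$ with at most $0.99m$ edges such that, for all $x$,*
$$|L_{G'}(x)-L_G(x)|=O\big(\ell^{15}\sqrt{n/m}\big)L_G(x).$$
*The new weights are integers and are at most twice the old ones.*

The main result follows by iteration.

*Proof of Theorem 1.1.* Apply Theorem 5.1 as long as the graph has more than $Cn\ell^{30}/\epsilon^2$ edges. The edge counts decrease geometrically. So there are $O(\log n)$ rounds, their total time is $O(m)$, and the weights grow by a factor $n^{O(1)}$. The errors increase geometrically and sum to $O(\epsilon/\sqrt C)$, which is at most $\epsilon/2$ for large $C$. The overall factor lies between $1-\epsilon/2$ and $e^{\epsilon/2}\le1+\epsilon$. If the time bound is exceeded, we stop and return the empty graph. ∎

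### 5.1 The Algorithm

Compute a port system by Theorem 4.2, and put $\omega_e=w_e/\bar w_e\in[1,2)$. We choose a vector $\xi\in\mathbb R^F$ with $|\xi_e|\le\omega_e$, initially zero, and give $e$ the new weight $w_e+\xi_e\bar w_e$. The edge disappears if $\xi_e=-\omega_e$. The *balance* of a port is $b_u(\xi)=\sum_{e\ni u}\xi_e$. There are three cases.

**Case 1: $\Delta\le\log^3n$.**

1. Draw independent signs $s_e$, put $\xi^0_e=s_e\omega_e$, and run the test of Theorem 3.1. Let $\lambda=\Theta(\sqrt\Delta\,\ell^2)$ be its norm bound.
2. Call a left port $u$ *usable* if $|b_u(\xi^0)|\le\lambda\ell$ and neither $u$ nor any neighbor is flagged.
3. Go through the usable ports in order. Skip $u$ if some neighbor $v$ currently has $|b_v(\xi)|\ge4\lambda\ell$. Otherwise draw a fresh sign $\sigma_u$, and set $\xi_e=\sigma_u\xi_e^0$ for all edges at $u$.

If $\Delta>\log^3n$, form a maximal collection of disjoint pairs of parallel edges of $P$.

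**Case 2: the pairs cover at least half of $F$.** For each pair $e,f$, draw a sign $s$ and set $\xi_e=-\xi_f=s\min(\omega_e,\omega_f)$.

**Case 3: otherwise.**

1. Remove the paired edges from $F$, so that $P$ is simple. Draw independent signs and put $\xi^0_e=s_e\omega_e$.
2. Let $b^*=C\sqrt{\Delta\log n}$ for a large constant $C$. For each port with $4\sqrt{\Delta\ell}<|b_u(\xi^0)|\le b^*$, randomly order its edges that have the sign of $b_u(\xi^0)$. Let $J_u$ be the shortest prefix with $\sum_{e\in J_u}\omega_e\ge|b_u(\xi^0)|$. For all other ports, let $J_u=\emptyset$.
3. Let $\xi^u$ be the restriction of $\xi^0$ to $J_u$, and set $\xi=\xi^0-\sum_u\xi^u$.

In Case 3 an edge lies in at most two sets $J_u$, so $\xi_e\in\{0,\pm\omega_e\}$. In Case 2 paired edges have the same class. Thus in all cases the new weights are integers in $[0,2w_e]$.

### 5.2 Correctness

The forms in Definition 4.1 vanish on the kernel of $L_G$. Modulo this kernel, choose coordinates in which $L_G(x)=\|x\|^2$, and identify forms with vectors. With $a_e=y_u+y_v+r_e$, we have
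$$\sum_{e\in F}a_ea_e^T\preceq I,\qquad\sum_uy_uy_u^T\preceq\frac\kappa\Delta I,\qquad\|r_e\|^2\le\frac1{\Delta Z},\qquad\sum_{e\in F}r_er_e^T\preceq O(\kappa)I.\tag{5}$$
The last bound follows from the first two.

We must bound the norm of $X(\xi)=\sum_e\xi_ea_ea_e^T$. Let $A(\xi)$ be the symmetric matrix with entries $\sum_{e=uv}\xi_e$. Put $g_u(\xi)=\sum_{e\ni u}\xi_er_e$ and $S(\xi)=\sum_e\xi_er_er_e^T$. Expanding gives
$$X(\xi)=\sum_ub_uy_uy_u^T+\sum_{u,v}A_{uv}y_uy_v^T+\sum_u(y_ug_u^T+g_uy_u^T)+S.\tag{6}$$
The first term has norm at most $(\kappa/\Delta)\max_u|b_u|$, and the second at most $(\kappa/\Delta)\|A\|$.

Call $\xi$ *tame* if $\|\sum_ug_ug_u^T\|=O(\kappa)$ and $\|S\|=O(\kappa/\sqrt\Delta)$. For tame $\xi$, Cauchy–Schwarz shows that the last two terms of (6) have norm $O(\kappa/\sqrt\Delta)$.

**Lemma 5.2.** *Let $\xi_e=s_ec_e$, with independent uniform signs $s_e$ and fixed $|c_e|\le2$. Fix a partition of $F$ into sets $J$ of size at most $\Delta$, and put $g_J=\sum_{e\in J}\xi_er_e$. Then w.h.p. $\|\sum_Jg_Jg_J^T\|=O(\kappa)$, and $\xi$ is tame.*

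*Proof.* By Corollary A.2(ii), w.h.p. $\|g_J\|^2=O(\log n/Z)$ for all $J$. Replace $g_J$ by zero when this bound fails. The matrices $g_Jg_J^T$ are independent, and their expectations sum to at most $4\sum_er_er_e^T$. Theorem A.1(i) proves the first claim.

Apply this claim to the partitions by left ports and by right ports. Corollary A.2(i) gives $\|S\|^2=O(\kappa\log n/(\Delta Z))$. So $\xi$ is tame. ∎

**Lemma 5.3.** *In all three cases, w.h.p. $\|X(\xi)\|=O(\kappa\ell^3/\sqrt\Delta)=O(\ell^{15}\sqrt{n/m})$.*

*Proof.* **Case 1.** Put $\sigma_u=0$ for the left ports that receive no sign. Let $A'$ be the submatrix of $A(\xi^0)$ on the unflagged ports, so that $\|A'\|\le\lambda$. Up to zero rows and columns, $A(\xi)$ arises from $A'$ by multiplying the row and column of each left port by $\sigma_u$. Hence $\|A(\xi)\|\le\lambda$. Each step changes the balance of a right port by at most $\lambda$, so all balances are $O(\lambda\ell)$. By (6), it remains to show that $\xi$ is tame.

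For a left port $u$ and a right port $v$, let $h_{uv}=\sum_{e=uv}\xi^0_er_e$. Condition on $\xi^0$ and on the flags. By Lemma 5.2 we may assume that $\xi^0$ is tame and $\|\sum h_{uv}h_{uv}^T\|=O(\kappa)$. The $\sigma_u$ form a martingale difference sequence.

The contribution of a left port $u$ to $S(\xi)$ lies between $\pm2\sum_{e\ni u}r_er_e^T$, a matrix of norm at most $2/Z$. Corollary A.2(i) gives $\|S\|^2=O(\kappa\log n/Z)=O(\kappa/\Delta)$.

For left ports, $g_u(\xi)=\sigma_ug_u(\xi^0)$, so their contribution to $\sum g_ug_u^T$ has norm $O(\kappa)$. For right ports,
$$\sum_vg_vg_v^T=\sum_{u,v}\sigma_u^2h_{uv}h_{uv}^T+\sum_u\sigma_uK_u,\qquad K_u=\sum_{v\sim u}\big(h_{uv}g_{v,u}^T+g_{v,u}h_{uv}^T\big),$$
where $g_{v,u}$ is the value of $g_v$ just before $u$ is processed. The first sum has norm $O(\kappa)$. By Cauchy–Schwarz,
$$\pm K_u\preceq B_u:=8\Delta\sum_{v\sim u}\sum_{e\ni v}r_er_e^T .$$
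Here $\|B_u\|\le8\Delta^2/Z$ and $\|\sum_uB_u\|=O(\Delta^2\kappa)$. By Corollary A.2(i), the second sum has squared norm $O(\Delta^4\kappa\log n/Z)=O(\kappa)$. Thus $\xi$ is tame.

**Case 2.** The first two terms of (6) vanish. The restrictions of $\xi$ to the first edges and to the second edges of the pairs are each tame by Lemma 5.2. The last two terms of (6) are linear in $\xi$, so they have norm $O(\kappa/\sqrt\Delta)$.

**Case 3.** W.h.p. all balances of $\xi^0$ are at most $b^*$ in absolute value. Theorem A.3 gives $\|A(\xi^0)\|=O(\sqrt\Delta)$. With Lemma 5.2 we obtain
$$\Big\|X(\xi^0)-\sum_ub_u(\xi^0)y_uy_u^T\Big\|=O(\kappa/\sqrt\Delta).\tag{7}$$
We claim that also
$$\Big\|\sum_u\Big(X(\xi^u)-b_u(\xi^u)y_uy_u^T\Big)\Big\|=O(\kappa/\sqrt\Delta).\tag{8}$$
By construction, $|b_u(\xi^0)-b_u(\xi^u)|\le4\sqrt{\Delta\ell}$ for every port. So (7) and (8) together prove the lemma.

By symmetry it suffices to prove (8) for the sum over left ports. Write $a_e=y_u+q_e$, where $q_e=y_v+r_e$, and define
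$$S_1=\sum_u|J_u|\,y_uy_u^T,\qquad S_2=\sum_u\sum_{e\in J_u}q_eq_e^T .$$
By Cauchy–Schwarz, the norm in question is $O(\sqrt{\|S_1\|\|S_2\|}+\|S_2\|)$. Since $|J_u|\le b^*+1$, we have $\|S_1\|=O(\kappa\sqrt{\log n/\Delta})$.

Suppose $u$ has degree $k\le\Delta$. At least $k/4$ of its edges have the sign of its balance. Hoeffding's inequality and the random order give
$$\Pr[e\in J_u]\le2e^{-2\ell\Delta/k}\cdot\frac{4(b^*+1)}k=O\Big(\frac{b^*}\Delta e^{-2\ell}\Big)=O\Big(\frac1{\sqrt{\Delta\log n}}\Big).$$
By (5), $\sum_eq_eq_e^T\preceq O(\kappa)I$. The sets $J_u$ of the left ports are independent. Since $P$ is simple, each of them contributes to $S_2$ a matrix of norm $O(\kappa/\Delta+b^*/(\Delta Z))$. Theorem A.1(i) and $\Delta>\log^3n$ now give $\|S_2\|=O(\kappa/\sqrt{\Delta\log n})$. This proves (8). ∎

### 5.3 Size of the Sparsifier

We show that w.h.p. at least $m/100$ edges disappear. Recall that $|F|\ge m/8$ and $N\Delta\le3m$.

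In Case 1, the flags make $O(\Delta N/\log^4n)=o(N)$ left ports unusable. The balance of any other left port is an entry of $A'\mathbf 1$. Since $\|A'\mathbf 1\|^2\le\lambda^2N$, at most $N/\ell^2$ further ports are unusable.

To count skipped ports, let $V_v$ be the sum of $A_{uv}(\xi)^2$ over the left ports processed so far. Then $V_v\le\lambda^2$. The sum over right ports
$$\Psi=\sum_v\cosh\big(b_v(\xi)/\lambda\big)\,e^{-V_v/(2\lambda^2)}$$
is a supermartingale that starts at a value at most $N$. Its increments are polylogarithmic, because $|b_v|\le(4\ell+1)\lambda$. By Azuma's inequality, it ends at a value at most $2N$ w.h.p. So only $O(Ne^{-4\ell})=O(N/\log^5n)$ right ports reach the threshold, and $o(N)$ left ports are skipped.

Thus all but $o(m)$ edges of $F$ receive a sign. In conditional expectation, each sign $\sigma_u$ deletes half of the edges at $u$. By Azuma's inequality, at least $|F|/3$ edges disappear.

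In Case 2 there are at least $m/32$ pairs, and each independently loses an edge with probability at least $1/2$. In Case 3, at least $m/16$ edges receive independent signs, and the sets $J_u$ contain at most $N(b^*+1)=o(m)$ edges. In both cases a Chernoff bound gives the claim.

### 5.4 Time Complexity

The port system takes time $O(m)$ by Theorem 4.2. The test in Case 1 takes time $O(N\Delta)=O(m)$ by Theorem 3.1. Parallel edges are paired by radix sort. Every other step handles each edge a constant number of times. This completes the proof of Theorem 5.1. ∎

## 6 Conclusion

We have shown that graphs with arbitrary integer weights can be sparsified to $O(n(\log\log n)^{30}/\epsilon^2)$ edges in $O(m)$ time, for all $\epsilon\in(0,1)$, with a spectral guarantee.

Whether $O(n/\epsilon^2)$ edges are possible in $O(m)$ time is left open. Most of the exponent $30$ comes from Lemma 4.5 and can probably be reduced. Removing the dependence on $\log\log n$ altogether seems to need another idea. Our test must amplify a bad vector by a polylogarithmic factor within one pass, and its guarantee becomes trivial when the degree is constant.

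## A Tail Bounds

Besides the standard scalar inequalities, we use the following results. All matrices are real and symmetric and have dimension $n^{O(1)}$.

**Theorem A.1** (Matrix Chernoff and Azuma inequalities [Tro12]).

*(i) If $X_k\succeq0$ are independent and $\|X_k\|\le b$, then w.h.p. $\|\sum X_k\|=O(\|\sum\mathbb EX_k\|+b\log n)$.*

*(ii) If $X_k$ is a martingale difference sequence and $X_k^2\preceq C_k$ for fixed matrices $C_k$, then w.h.p. $\|\sum X_k\|^2=O(\|\sum C_k\|\log n)$.*

**Corollary A.2.**

*(i) If $X_k$ is a martingale difference sequence and $\pm X_k\preceq B_k$ for fixed matrices $B_k$, then w.h.p. $\|\sum X_k\|^2=O(\max_k\|B_k\|\cdot\|\sum B_k\|\log n)$.*

*(ii) For fixed vectors $v_k$ and independent uniform signs $s_k$, w.h.p. $\|\sum s_kv_k\|^2=O(\sum\|v_k\|^2\log n)$.*

*Proof.* For (i), write $X_k=B_k^{1/2}Y_kB_k^{1/2}$ with $\|Y_k\|\le1$. Then $X_k^2\preceq\|B_k\|B_k$, and Theorem A.1(ii) applies. For (ii), apply that theorem to the matrices $s_k\begin{pmatrix}0&v_k\\v_k^T&0\end{pmatrix}$. ∎

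**Theorem A.3** ([BH16]). *Let $P$ be a simple graph with degrees at most $\Delta$. Let $A_{uv}=s_e\omega_e$ for its edges $e=uv$, with independent uniform signs $s_e$ and fixed $|\omega_e|\le2$, and let all other entries be zero. Then w.h.p. $\|A\|=O(\sqrt\Delta+\sqrt{\log n})$.*

**Theorem A.4** ([Bal86]). *If $U$ is uniform on $[-\frac12,\frac12]^k$ and $v$ is a unit vector, then the density of $\langle v,U\rangle$ is at most $\sqrt2$.*
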